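\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Reconstruction of the Dirichlet-to-Neumann map\\
from a single wave over a finite time interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One wave is generated outside an unknown medium and recorded on a surrounding sphere
for a finite time. We give a formula that computes from this record the whole
Dirichlet-to-Neumann map of the medium. Its error is bounded by a quantity computed
from the same record, for every bounded measurable medium. For a generic smooth
initial velocity the error can be made arbitrarily small if the medium is smooth and
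non-trapping, or smooth and radial, or belongs to a class of bounded measurable media
that contains fast star-shaped inclusions. In the radial case trapping is allowed and
the observation time is optimal.

\noindent AMS: 35R30, 35L05, 93B05
\end{abstract}

\section{Introduction and statements of the results}

Ikehata \cite{I} showed that a single wave observed over a finite time interval yields
the distance from a point to an unknown obstacle. We show that such a wave can yield as
much as all possible boundary experiments together.

The method of \cite{I} integrates the wave against $e^{-\tau t}$. The result solves an
elliptic equation up to an unknown remainder, which is small because $\tau$ is large.
We keep $\tau$ fixed and vary the weight instead. The remainder is still unknown, but
its {\it energy} can be read off from the data, and so it can be minimized.

\subsection{The problem and the indicator function}

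All functions are real-valued. Put $B_r=\{x\in\R^3\,\vert\,|x|<r\}$ and $\Omega=B_R$.
A {\it medium} is a pair $(\rho,\gamma)$, consisting of a measurable function and a
measurable symmetric matrix, such that
$$
\kappa^{-1}\le\rho\le\kappa,\qquad \kappa^{-1}I_3\le\gamma\le\kappa I_3
$$
for some $\kappa\ge1$, and $\rho=1$, $\gamma=I_3$ outside a compact subset of $\Omega$.

Let $0<T<\infty$ and $\omega=\{R<|x|<R+T\}$. Given $f\in L^2(\omega)$, extended by zero,
let $u=u^f$ be the finite energy solution of
\begin{equation}\label{wave}
\rho\,\partial_t^2u-\nabla\cdot\gamma\nabla u=0\ \text{ in }\R^3\times\R,\qquad
u(x,0)=0,\qquad \partial_tu(x,0)=f(x).
\end{equation}
For $\tau\ge0$ and $\phi\in H^{1/2}(\partial\Omega)$ let $v=v_{\tau,\phi}\in H^1(\Omega)$ solve
$$
\nabla\cdot\gamma\nabla v-\tau^2\rho v=0\ \text{ in }\Omega,\qquad v=\phi\ \text{ on }\partial\Omega.
$$
The Dirichlet-to-Neumann map is $\Lambda(\tau)\phi=\partial v/\partial\nu$, where $\nu$ is the
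outward unit normal.

\medskip
\noindent{\bf Inverse Problem.} Find $\Lambda(\tau)$ for all $\tau\ge0$ from $u$ on
$\partial\Omega\times\,]0,T[$ for {\it one} known $f$.
\medskip

For a smooth function $g$ on $[0,\infty[$ with support in $[0,T[$ set
$$
u_g(x)=\int_0^Tg(t)u(x,t)\,dt,\qquad g_s(t)=g(t+s),
$$
and
\begin{equation}\label{defE}
E(g)=-2\int_0^T\!\int_{\partial\Omega}u_{g_s'}\,\frac{\partial u_{g_s}}{\partial\nu}\,dS\,ds .
\end{equation}
As in \cite{I}, the data and $f$ give $u$ in $(\R^3\setminus\overline\Omega)\times\,]0,T[$ by
solving an exterior Dirichlet problem for the free wave equation. Hence $u_g$ and
$\partial u_g/\partial\nu$ on $\partial\Omega$ are known, and so is $E(g)$.

For $g\in C_0^\infty(]0,T[)$ we define the {\it indicator function}
\begin{equation}\label{defJ}
J(g;\tau,\phi)=\|u_g-\phi\|^2_{H^{1/2}(\partial\Omega)}+\|u_k\|^2_{L^2(\partial\Omega)}+E(k),
\qquad k=g''-\tau^2g .
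\end{equation}
It is quadratic in $g$, and no knowledge of the medium is needed to compute it.

\begin{theorem}\label{T1}
For every medium, every $f\in L^2(\omega)$ and every $g\in C_0^\infty(]0,T[)$ we have $J\ge0$ and
\begin{equation}\label{bound}
\Big\|\frac{\partial u_g}{\partial\nu}-\Lambda(\tau)\phi\Big\|_{H^{-1/2}(\partial\Omega)}
\le C\,J(g;\tau,\phi)^{1/2},
\end{equation}
where $C$ depends only on $R$, $\kappa$ and $\tau$.
\end{theorem}

We call $f$ {\it complete} for the medium if
$$
\inf_g J(g;\tau,\phi)=0\qquad\text{for all }\tau\ge0\text{ and }\phi\in H^{1/2}(\partial\Omega).
$$
Completeness is a property of the recorded data.

\subsection{The main result}

Consider the following three conditions on the medium and the observation time. The
travel time metric is $G=\rho\gamma^{-1}$.

\begin{itemize}
\item[(M1)] The medium is smooth, the supremum $L$ of the lengths of the geodesic segments
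of $G$ in $\overline\Omega$ is finite, and $T>L$.

\item[(M2)] The medium is smooth, $\rho$ and $\gamma$ are scalar functions of $r=|x|$, and
$T>L=2\int_0^R\sqrt{\rho/\gamma}\,dr$.

\item[(M3)] For some $\theta\in\,]0,1[$ we have, in the sense of distributions,
$$
x\cdot\nabla\gamma\le\theta\gamma,\qquad x\cdot\nabla\rho\ge-\theta\rho,
$$
and $T>T_0$. Here $T_0$ is the number fixed in Subsection 3.2. It depends only on $R$,
$\kappa$ and $\theta$.
\end{itemize}

Condition (M1) allows caustics, and (M2) allows trapped rays. Condition (M3) requires no
continuity. For example, it holds for $\rho=1$ and $\gamma=I_3+h\chi_D$, where $D$ is any open
set with $\overline D\subset\Omega$ that is star-shaped about the origin, and $h=h(x/|x|)$ is any
bounded measurable positive matrix.

Let $C_0^\infty(\overline\omega)$ be the Fr\'echet space of smooth functions on $\R^3$ supported
in $\overline\omega$.

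\begin{theorem}\label{T2}
Assume (M1), (M2) or (M3). Then the complete initial velocities contain a dense $G_\delta$
subset of $L^2(\omega)$ and a dense $G_\delta$ subset of $C_0^\infty(\overline\omega)$.

If $f$ is complete, then for all $\tau\ge0$ and $\phi\in H^{1/2}(\partial\Omega)$ the formula
\begin{equation}\label{formula}
\Lambda(\tau)\phi=\lim_{j\to\infty}\int_0^Tg_j(t)\,\frac{\partial u}{\partial\nu}(\,\cdot\,,t)\,dt
\quad\text{in }H^{-1/2}(\partial\Omega)
\end{equation}
holds for any sequence $(g_j)$ minimizing $J(\,\cdot\,;\tau,\phi)$. Every other medium that gives
the same $u$ on $\partial\Omega\times\,]0,T[$ for this $f$ has the same $\Lambda(\tau)$ for all
$\tau\ge0$.
\end{theorem}

The other medium is only assumed to be bounded and measurable. The integral in
\eqref{formula} stands for $\partial u_{g_j}/\partial\nu$. The procedure is as follows.

\begin{itemize}
\item[(i)] Generate one wave and record it on $\partial\Omega\times\,]0,T[$.
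\item[(ii)] Compute its normal derivative from the exterior problem.
\item[(iii)] Choose $\tau$ and $\phi$, and find a weight $g$ that makes \eqref{defJ} small.
\item[(iv)] Take $\partial u_g/\partial\nu$ as $\Lambda(\tau)\phi$. The error is at most $CJ^{1/2}$.
\end{itemize}

The same record serves for all $\tau$ and $\phi$. If the normal derivative is measured too,
then $f$ need not be known.

\begin{corollary}\label{C1}
Let $f$ be complete for $(\rho_1,\gamma_1)$. Let $(\rho_2,\gamma_2)$ be a medium that gives the
same $u$ on $\partial\Omega\times\,]0,T[$.
\begin{itemize}
\item[(a)] If both media are smooth, then there is a diffeomorphism $\Phi$ of
$\overline\Omega$, equal to the identity on $\partial\Omega$, such that
$$
\rho_2\circ\Phi=\frac{\rho_1}{|\det\Phi'|},\qquad
\gamma_2\circ\Phi=\frac{\Phi'\gamma_1(\Phi')^T}{|\det\Phi'|}.
$$
\item[(b)] If $\gamma_1=\gamma_2=I_3$, then $\rho_1=\rho_2$ a.e.
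\item[(c)] Let $\gamma_j=I_3+h_j\chi_{D_j}$, where $D_j$ is open, $\overline{D_j}\subset\Omega$ and
$\R^3\setminus\overline{D_j}$ is connected. Assume that each $h_j$ is uniformly positive definite
or uniformly negative definite on $D_j$. Then $\overline{D_1}=\overline{D_2}$.
\end{itemize}
\end{corollary}

The sign conditions in (c) are those of Inverse Problem II in \cite{I}. For the inclusions
covered by (M3), and generic $f$, we thus obtain the whole shape and not only a distance.
The interior is unknown and the boundary may be arbitrarily irregular.

Two features of Theorem \ref{T2} cannot be improved.

First, {\it some condition on $f$ is necessary}. Let $\rho=1$ and
$\gamma=I_3+a(x)(|x|^2I_3-x\otimes x)$ with $0\le a\in C_0^\infty(\Omega)$, $a\not\equiv0$. Then
$\gamma\nabla u=\nabla u$ for radial $u$. For radial $f$ this medium therefore gives the same wave
as the homogeneous one. By \eqref{mono} below, the two maps $\Lambda(0)$ differ.

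Second, {\it the time $L$ is optimal for every medium in (M2)}. If $T<L$, an increase of $\rho$ in
a small ball about the origin does not affect the data for any $f$, by the finite speed of
propagation. It does change $\Lambda(1)$.

\subsection{Further remarks and construction of the paper}

With all boundary sources, the boundary control method of Belishev and Kurylev \cite{BK, KKL}
determines a smooth medium in finite time. Liu and Oksanen \cite{LO} and Yang \cite{Y} give
formulae that pass from such complete dynamical data to elliptic quantities.

Much less is known for one source outside the medium. Rakesh \cite{Ra} determined a strictly
convex homogeneous inclusion. Helin, Lassas and Oksanen \cite{HLO1} constructed one singular
source that determines the scattering relation in finite time. This gives the metric only in
classes where that relation is known to determine it. They obtained the scattering relation
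from white noise observed for all time in \cite{HLO2}. As recalled in \cite{HLO1}, one generic
boundary value observed for all time determines the boundary spectral data when the spectrum is
simple.

Feizmohammadi and Kian \cite{FK} recover a potential from one source when the speed is known.
Oksanen, Rakesh and Salo \cite{ORS} recover the leading coefficients from finitely many plane
waves and their complementary solutions. They assume that there are no caustics, that a strictly
convex function exists, and that a spanning condition holds. Results such as \cite{SU} use
initial data that do not vanish in the unknown region. We know of no earlier result that
recovers the Dirichlet-to-Neumann map from one exterior wave of finite energy in finite time.

Several ingredients are borrowed. Computing interior energies from boundary values goes back to
Blagoveshchenskii and underlies the boundary control method \cite{KKL}. The idea that shifts of
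one trajectory can generate all trajectories is the fundamental lemma of Willems et al.\
\cite{W}; see \cite{LM} for an infinite-dimensional version. The proof of Lemma \ref{L1} follows
Russell \cite{Ru} and Bardos, Lebeau and Rauch \cite{BLR}, and uses the multiplier of Morawetz
\cite{M}. The main new step is Proposition \ref{P2}. It shows that an arbitrarily small change
of $f$ turns the wave, on a short time interval, into an exact finite sum of exponential
solutions, one of which is prescribed.

Section 2 contains the proofs of the theorems and the corollary. The key lemma on
controllability is stated in Subsection 2.2 and proved in Section 3. Section 4 lists what
remains open.

\section{The method}

Let $A=-\rho^{-1}\nabla\cdot\gamma\nabla$ be the nonnegative self-adjoint operator on
$L^2(\R^3,\rho\,dx)$ with form domain $H^1(\R^3)$. For any $f\in L^2(\R^3)$ the solution of
\eqref{wave} is $u^f(t)=A^{-1/2}\sin(t\sqrt A)f$. It is odd in $t$, and
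\begin{equation}\label{growth}
\|u^f(t)\|_{H^1}+\|\partial_tu^f(t)\|_{L^2}\le C(1+|t|)\|f\|_{L^2}.
\end{equation}
We often use the following form of the finite speed of propagation. It is the usual energy
estimate on shrinking balls, whose boundaries stay in the homogeneous region.

\begin{itemize}
\item[(F)] Let $b>R$. If a finite energy solution in $B_b\times\R$ has zero Cauchy data in $B_b$
at $t=t_0$, then it vanishes in $\Omega$ for $|t-t_0|\le b-R$.
\end{itemize}

\subsection{A basic identity and the proof of Theorem \ref{T1}}

Let $g$ be smooth on $[0,\infty[$ with support in $[0,T[$. Integration by parts in $t$ gives
\begin{equation}\label{ell}
\nabla\cdot\gamma\nabla u_g=\rho\,u_{g''}-g(0)f\quad\text{in }\R^3 .
\end{equation}
The last term vanishes in $\Omega$. The coefficients are constant near $\partial\Omega$, so $u_g$
is of class $H^2$ there. Its normal derivatives from the two sides therefore agree.

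\begin{proposition}\label{P1}
For every such $g$,
\begin{equation}\label{energy}
E(g)=\int_\Omega\big(\rho\,u_{g'}^2+\gamma\nabla u_g\cdot\nabla u_g\big)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
The map $s\mapsto u_{g_s}$ is smooth with values in $H^1(\R^3)$, and its derivative is $u_{g_s'}$.
Let $e(s)$ be the right-hand side of \eqref{energy} with $g_s$ in place of $g$. By \eqref{ell}
and Green's formula,
$$
e'(s)=2\int_\Omega\big(\rho\,u_{g_s''}u_{g_s'}+\gamma\nabla u_{g_s}\cdot\nabla u_{g_s'}\big)dx
=2\int_{\partial\Omega}u_{g_s'}\frac{\partial u_{g_s}}{\partial\nu}\,dS .
$$
Since $g_T=0$, we have $e(T)=0$. Integration over $[0,T]$ gives $e(0)=E(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{P1} shows that $J\ge0$. Together with the Friedrichs inequality it gives
$$
\|u_k\|^2_{L^2(\Omega)}\le C\big(\|\nabla u_k\|^2_{L^2(\Omega)}+\|u_k\|^2_{L^2(\partial\Omega)}\big)\le CJ .
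$$
By \eqref{ell}, the function $z=u_g-v_{\tau,\phi}$ satisfies
$$
\nabla\cdot\gamma\nabla z-\tau^2\rho z=\rho\,u_k\ \text{ in }\Omega,\qquad
z=u_g-\phi\ \text{ on }\partial\Omega .
$$
Hence $\|z\|_{H^1(\Omega)}\le CJ^{1/2}$. The weak definition of the normal derivative gives
$$
\|\partial z/\partial\nu\|_{H^{-1/2}(\partial\Omega)}
\le C\big(\|z\|_{H^1(\Omega)}+\|u_k\|_{L^2(\Omega)}\big)\le CJ^{1/2},
$$
which is \eqref{bound}.
\end{proof}

\subsection{Waves that become sums of exponentials}

In case (M2), let $P_N$ be the projection onto the spherical harmonics of degree at most $N$ in
the angular variable. In cases (M1) and (M3), let $P_N$ be the identity. In each case $P_N$
commutes with $A$, and $P_Nf\to f$ in $L^2(\R^3)$, in $H^1(\R^3)$ and in
$C_0^\infty(\overline\omega)$ for $f$ in the respective space.

The conditions (M1)--(M3) are needed for the following lemma, which is proved in Section 3.

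\begin{lemma}\label{L1}
Assume (M1), (M2) or (M3). There are $T_1\in\,]0,T[$ and $R_0>R$ with the following property.
For each $R_1\in\,]R,R_0]$ and each $N$ there is a constant $C$ such that, for every
$y=P_Ny\in H^1(B_{R_1})\times L^2(B_{R_1})$, some $f\in L^2(\R^3)$ satisfies
$$
f=0\ \text{ in }B_{R_1},\qquad \|f\|_{L^2}\le C\|y\|,\qquad
(u^f,\partial_tu^f)(T_1)=y\ \text{ in }B_{R_1}.
$$
\end{lemma}

For $\tau>0$ let $\mathcal W_\tau$ be the set of functions $W=(A+\tau^2)^{-1}F$, where
$F\in L^2(\R^3)$ vanishes in $B_{R_0}$ and $F=P_NF$ for some $N$.

\begin{lemma}\label{L2}
The traces of the elements of $\mathcal W_\tau$ are dense in $H^{1/2}(\partial\Omega)$.
\end{lemma}

\begin{proof}
Let $\psi\in H^{-1/2}(\partial\Omega)$ annihilate these traces. Let $z\in H^1(\R^3)$ solve
$$
\int_{\R^3}\big(\gamma\nabla z\cdot\nabla\varphi+\tau^2\rho z\varphi\big)dx
=\langle\psi,\varphi|_{\partial\Omega}\rangle,\qquad\varphi\in H^1(\R^3).
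$$
Taking $\varphi=W$ gives $\int zF\,dx=0$ for all the above $F$. Thus $z=0$ for $|x|>R_0$. Since
$z$ is analytic for $|x|>R$, it vanishes there too. Then $z|_\Omega\in H_0^1(\Omega)$ solves the
homogeneous equation, so $z=0$ and $\psi=0$.
\end{proof}

Define two elements of $H^1(\Omega)^4$ by
$$
\mathcal T_fg=\big(u^f_g,\,u^f_{g'},\,u^f_{g''},\,u^f_{g'''}\big),\qquad
V(\tau,\phi)=\big(v,\,-\tau v,\,\tau^2v,\,-\tau^3v\big),\quad v=v_{\tau,\phi}.
$$

\begin{proposition}\label{P2}
Assume (M1), (M2) or (M3). Let $\tau>0$, $W\in\mathcal W_\tau$ and $\phi=W|_{\partial\Omega}$.
Then the set of $f\in C_0^\infty(\omega)$ such that
$$
\mathcal T_fg=V(\tau,\phi)\qquad\text{for some }g\in C_0^\infty(]0,T[)
$$
is dense in $L^2(\omega)$ and in $C_0^\infty(\overline\omega)$.
\end{proposition}

\begin{proof}
It suffices to approximate a given $f_0\in C_0^\infty(\omega)$ with $f_0=P_Nf_0$ for some $N$,
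since such functions are dense in both spaces. We enlarge $N$ so that also $W=P_NW$. Choose
$R_1\in\,]R,R_0]$ and $\delta>0$ such that
$$
\operatorname{supp}f_0\subset\{R_1<|x|<R+T-\delta\},\qquad R+2\delta<R_1,\qquad
2\delta<T_1<T-3\delta .
$$

{\it Step 1. Approximation of the state at time $T_1$.}
Put $Y(t)=(u^{f_0},\partial_tu^{f_0})(t)$ and $w_\sigma=(A+\sigma^2)^{-1}f_0$. Then
$$
\int_0^\infty e^{-\sigma t}Y(t)\,dt=(w_\sigma,\sigma w_\sigma),\qquad\sigma>0 .
$$
Let $\ell$ be a continuous linear functional on $H^1(\R^3)\times L^2(\R^3)$ that vanishes on these
pairs for all $\sigma>\tau$. By \eqref{growth} and the uniqueness of the Laplace transform,
$\ell(Y(t))=0$ for all $t\ge0$. So $Y(T_1)$ lies in the closed span of the pairs with
$\sigma>\tau$.

Given $\eta>0$, we can therefore choose distinct numbers $\sigma_1,\dots,\sigma_m>\tau$ and
coefficients $c_1,\dots,c_m$ such that
$$
y=\sum_{j=1}^mc_j(w_{\sigma_j},\sigma_jw_{\sigma_j})+\eta\,(W,\tau W)-Y(T_1)
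$$
has norm at most $C\eta$, with $C$ independent of $\eta$. Note that $y=P_Ny$.

{\it Step 2. Exact correction.}
Apply Lemma \ref{L1} to the restriction of $y$ to $B_{R_1}$. We get $f_1$, vanishing in
$B_{R_1}$, with $\|f_1\|_{L^2}\le C\eta$. The function
$$
Z(x,t)=\sum_{j=1}^mc_je^{\sigma_j(t-T_1)}w_{\sigma_j}(x)+\eta\,e^{\tau(t-T_1)}W(x)
$$
solves the wave equation in $B_{R_1}\times\R$, because $f_0$ and $(A+\tau^2)W$ vanish in
$B_{R_1}$. At $t=T_1$ it has the same Cauchy data in $B_{R_1}$ as $u^{f_0+f_1}$. By (F), the two
functions agree in $\Omega$ for $|t-T_1|\le2\delta$.

Let $f_\eta$ equal $f_0+f_1$ for $|x|<R+T-\delta$ and zero elsewhere. By (F) again, this
truncation does not change the wave in $\Omega\times[0,T-\delta]$. Hence
\begin{equation}\label{exact}
u^{f_\eta}=Z\ \text{ in }\Omega\times[T_1-2\delta,T_1+2\delta],\qquad
\|f_\eta-f_0\|_{L^2}\le C\eta .
\end{equation}

{\it Step 3. Smoothing.}
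Let $\psi\in C_0^\infty(]-1,1[)$ be even and nonnegative with integral one. Put
$\psi_\epsilon(t)=\epsilon^{-1}\psi(t/\epsilon)$ for $0<\epsilon<\delta$. The convolution of
$u^{f_\eta}$ with $\psi_\epsilon$ in $t$ is an odd solution. It is thus $u^f$ with
$$
f=\int\psi_\epsilon(t)\cos(t\sqrt A)f_\eta\,dt
=\int\psi_\epsilon(t)\cos(t\sqrt{-\triangle})f_\eta\,dt
=\widehat\psi(\epsilon\sqrt{-\triangle})f_\eta .
$$
The second equality holds because the free wave issued from $f_\eta$ does not reach $\Omega$ for
$|t|<\delta$. The function $f$ is smooth and is supported within distance $\epsilon$ of
$\operatorname{supp}f_\eta$. So $f\in C_0^\infty(\omega)$. If first $\eta\to0$ and then
$\epsilon\to0$, then $f\to f_0$ in every Sobolev space.

{\it Step 4. Choice of the weight.}
By \eqref{exact}, in $\Omega\times\,]T_1-\delta,T_1+\delta[$ we have
$$
u^f=\sum_{j=1}^mc_j'e^{\sigma_jt}w_{\sigma_j}+\eta'e^{\tau t}W,\qquad\eta'>0 .
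$$
Distinct exponentials are linearly independent on every interval. So there is
$g\in C_0^\infty(]T_1-\delta,T_1+\delta[)$ with
$$
\int g(t)e^{\sigma_jt}dt=0\quad(1\le j\le m),\qquad\int g(t)e^{\tau t}dt=\frac1{\eta'} .
$$
Integration by parts gives $u^f_{g^{(i)}}=(-\tau)^iW$ in $\Omega$ for every $i\ge0$. Since
$W=v_{\tau,\phi}$ in $\Omega$, this proves $\mathcal T_fg=V(\tau,\phi)$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $X$ be $L^2(\omega)$ or $C_0^\infty(\overline\omega)$. For $\tau\ge0$,
$\phi\in H^{1/2}(\partial\Omega)$ and $\epsilon>0$ set
$$
\mathcal O(\tau,\phi,\epsilon)=\big\{f\in X\,\big\vert\,
\|\mathcal T_fg-V(\tau,\phi)\|<\epsilon\ \text{ for some }g\in C_0^\infty(]0,T[)\big\}.
$$
For fixed $g$ the map $f\mapsto\mathcal T_fg$ is continuous by \eqref{growth}. So this set is open.

It is also dense. Indeed, $V$ is continuous on $[0,\infty[\,\times H^{1/2}(\partial\Omega)$. By
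Lemma \ref{L2} there are $\tau'>0$ and $W\in\mathcal W_{\tau'}$ such that
$V(\tau',W|_{\partial\Omega})$ is within $\epsilon$ of $V(\tau,\phi)$. Now Proposition \ref{P2} applies.

Let $(\tau_j,\phi_j)$ be a dense sequence in $[0,\infty[\,\times H^{1/2}(\partial\Omega)$. By
Baire's theorem,
$$
X_0=\bigcap_{j,n\ge1}\mathcal O(\tau_j,\phi_j,1/n)
$$
is a dense $G_\delta$ subset of $X$. For $f\in X_0$, the closure of the range of $\mathcal T_f$
contains every $V(\tau_j,\phi_j)$. It therefore contains every $V(\tau,\phi)$.

We have $u_k=u_{g''}-\tau^2u_g$ and $u_{k'}=u_{g'''}-\tau^2u_{g'}$. Both combinations vanish when
$\mathcal T_fg$ is replaced by $V(\tau,\phi)$. Hence Proposition \ref{P1} and the trace theorem give
$$
J(g;\tau,\phi)\le C\,\|\mathcal T_fg-V(\tau,\phi)\|^2 .
$$
So every $f\in X_0$ is complete. Formula \eqref{formula} follows from Theorem \ref{T1}.

Finally, suppose that a second medium gives the same data for a complete $f$. The difference of
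the two waves has zero initial data and vanishes on $\partial\Omega\times\,]0,T[$. By uniqueness
for the exterior Dirichlet problem it vanishes outside $\Omega$ for $0<t<T$. The two media thus
have the same $J$ and the same $\partial u_g/\partial\nu$. Theorem \ref{T1} holds for both, so both
Dirichlet-to-Neumann maps are given by the limit \eqref{formula}. \hfill$\Box$

\subsection{Proof of Corollary \ref{C1}}

The last paragraph used only the completeness of $f$. So $\Lambda_1(\tau)=\Lambda_2(\tau)$ for all
$\tau\ge0$.

(a) Put $\mu=(\rho/\sqrt{\det G})^{1/2}$ and $q=\mu^{-1}\triangle_G\mu$. Then
$\mu A\mu^{-1}=-\triangle_G+q$, and $\mu=1$ near $\partial\Omega$. The map $\Lambda(\tau)$ is
meromorphic in $\tau^2$. Its poles and residues give the Dirichlet eigenvalues of
$-\triangle_G+q$ and the normal derivatives of an orthonormal basis of eigenfunctions.

These boundary spectral data determine a smooth compact Riemannian manifold and a smooth real
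potential, up to an isometry that fixes the boundary \cite{BK}, \cite[Chapter 3]{KKL}. Let $\Phi$
be this isometry. Both $\mu_1$ and $\mu_2\circ\Phi$ solve $(-\triangle_{G_1}+q_1)\mu=0$ with
boundary value $1$. Zero is not a Dirichlet eigenvalue, so $\mu_1=\mu_2\circ\Phi$. The claim follows
from $\rho\,dx=\mu^2dV_G$ and $\gamma=\rho G^{-1}$.

(b) Differentiating $\Lambda_1=\Lambda_2$ with respect to $\tau^2$ at $0$ gives
$\int_\Omega(\rho_1-\rho_2)v\tilde v\,dx=0$ for all harmonic $v,\tilde v\in H^1(\Omega)$. These
products span a dense subspace of $L^2(\Omega)$ by Calder\'on's argument \cite{C}.

(c) Let $\Lambda^\circ$ be the map $\Lambda(0)$ of the homogeneous medium. For a harmonic
polynomial $p$ we have the well-known inequalities \cite{I2}
\begin{equation}\label{mono}
\int_\Omega(I_3-\gamma^{-1})\nabla p\cdot\nabla p\,dx
\le\big\langle(\Lambda(0)-\Lambda^\circ)p,p\big\rangle
\le\int_\Omega(\gamma-I_3)\nabla p\cdot\nabla p\,dx .
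\end{equation}
For either sign of $h_j$, the modulus of the middle term is therefore comparable to
$\int_{D_j}|\nabla p|^2dx$. Hence
$$
\int_{D_1}|\nabla p|^2dx\le C\int_{D_2}|\nabla p|^2dx .
$$
Suppose that $D_1\setminus\overline{D_2}$ contains a closed ball $\overline B$. The complement of
$\overline{D_2}\cup\overline B$ is connected. By Runge's theorem there are harmonic polynomials whose
gradients tend uniformly to $0$ on $\overline{D_2}$ and to $(1,0,0)$ on $\overline B$. This
contradicts the last inequality. So $D_1\subset\overline{D_2}$, and by symmetry
$\overline{D_1}=\overline{D_2}$. \hfill$\Box$

\section{Proof of Lemma \ref{L1}}

By extending $y$, it suffices to treat $R_1=R_0$. Let
$$
\mathcal H=H^1(\R^3)\times L^2(\R^3),\qquad\mathcal H_0=H^1(B_{R_0})\times L^2(B_{R_0}),
$$
and let $U(t)$ be the propagator of the wave equation on $\mathcal H$. Let
$\mathsf r:\mathcal H\to\mathcal H_0$ be the restriction. Given $R_2>R_0$, let
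$\mathsf e:\mathcal H_0\to\mathcal H$ be the extension obtained by radial reflection and a radial
cutoff supported in $B_{R_2}$. All these operators commute with $P_N$. Set
$$
K(t)=\mathsf r\,U(t)\,\mathsf e,\qquad
\mathcal R\xi=\big(\mathsf r\,U(jT_1)\xi\big)_{j=-1,0,1}.
$$

We shall choose $R_0$, $R_2$ and $T_1$ so that
\begin{equation}\label{onto}
\mathcal R:P_N\mathcal H\longrightarrow(P_N\mathcal H_0)^3\quad\text{is onto.}
\end{equation}
This implies the lemma. Indeed, by the open mapping theorem there is $\xi$ with
$\mathcal R\xi=(0,0,y)$ and $\|\xi\|\le C\|y\|$. Let $v$ be the solution with Cauchy data $\xi$.
Then $v(t)-v(-t)=u^f(t)$ with $f=2\partial_tv(0)$. This $f$ vanishes in $B_{R_0}$, and the Cauchy
data of $u^f$ in $B_{R_0}$ at time $T_1$ equal $y$.

To prove \eqref{onto}, put $Q(y_{-1},y_0,y_1)=\sum_jU(-jT_1)\,\mathsf e\,y_j$. Then
\begin{equation}\label{param}
\mathcal RQ=\mathrm{Id}+\mathcal K,
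\end{equation}
where $\mathcal K$ is a $3\times3$ matrix with zero diagonal and entries $K(\pm T_1)$,
$K(\pm2T_1)$.

\subsection{The cases (M1) and (M2)}

Choose $T_1\in\,]L,T[$ and $R<R_0<R_2$ such that $L+2\sqrt{R_2^2-R^2}<T_1$. In case (M1), a
{\it ray} will mean any unit speed geodesic of $G$. In case (M2) it will mean one that passes
through the origin. Rays are straight outside $\Omega$ and never return to a ball $B_r$, $r\ge R$,
after leaving it. So every ray stays in $\overline{B_{R_2}}$ for a time less than $T_1$.

We use two classical theorems for the wave equation with smooth time-independent coefficients.
\begin{itemize}
\item The wave front set of a solution is a union of null bicharacteristics, which project to
unit speed geodesics \cite[Theorem 26.1.1]{H}.
\item If a solution in $\R^3\times\,]t_0-s,t_0+s[$ vanishes in $O\times\,]t_0-s,t_0+s[$, where $O$
is open, then it vanishes wherever $\operatorname{dist}_G(x,O)<s-|t-t_0|$. This is Tataru's theorem
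\cite{T, KKL}. It applies to distributions after mollification in $t$.
\end{itemize}

{\it The range is closed.}
Let $y\in P_N\mathcal H_0$, and let $v$ be the solution with Cauchy data $\mathsf e\,y$. In case
(M2), $v$ is annihilated by $\prod_{l=0}^N(\triangle_{S^2}+l(l+1))$. The principal symbol of this
operator at the covector $(x,\zeta)$ is $\pm|x\times\zeta|^{2N+2}$. So the wave front set of $v$
lies in $\{x\times\zeta=0\}$.

In both cases, then, the singularities of $v$ travel on rays that are in $\overline{B_{R_2}}$ at
$t=0$. Thus $v$ is smooth near $\overline{B_{R_0}}\times\{t\}$ when $|t|\ge T_1$. By the closed graph
theorem $K(t)$ is bounded from $P_N\mathcal H_0$ into $H^2(B_{R_0})\times H^1(B_{R_0})$. Hence
$\mathcal K$ is compact on $(P_N\mathcal H_0)^3$. By \eqref{param}, the range in \eqref{onto} contains a
closed subspace of finite codimension, so it is closed.

{\it The range is dense.}
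Let $(\ell_{-1},\ell_0,\ell_1)$ be a functional on $(P_N\mathcal H_0)^3$ that annihilates the range.
Composing it with $P_N$, we get a functional on $\mathcal H_0^3$ that annihilates
$\mathcal R\mathcal H$. Write
$$
\ell_j\big(\mathsf r(v_0,v_1)\big)=\int\rho\,a_jv_1\,dx-\langle b_j,\rho v_0\rangle ,
$$
where $a_j\in L^2(\R^3)$ and $b_j\in H^{-1}(\R^3)$ are supported in $\overline{B_{R_0}}$.

Let $z$ vanish for $t<-T_1$ and solve the wave equation except at the three times $jT_1$, where
$(z,\partial_tz)$ jumps by $(a_j,b_j)$. Let $v$ be the solution with Cauchy data
$\xi\in\mathcal H$. The quantity
$$
\int\rho\,z\,\partial_tv\,dx-\langle\partial_tz,\rho v\rangle
$$
is constant between the jumps. For $t>T_1$ it equals $\sum_j\ell_j(\mathsf r\,U(jT_1)\xi)=0$. Since
$\xi$ is arbitrary, $z=0$ for $t>T_1$.

So $z$ has compact support in space and time. Its Fourier transform in $t$ satisfies
$(\triangle+\lambda^2)\widehat z=0$ for $|x|>R_0$ and vanishes for large $|x|$. By analyticity,
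$z=0$ for $|x|>R_0$.

Every point of $\overline{B_{R_0}}$ lies on a ray. Its distance from $\{|x|>R_0\}$ is therefore less
than $T_1/2$. Tataru's theorem, applied on $]-T_1,0[$ and on $]0,T_1[$, shows that the Cauchy data
of $z$ vanish at $t=\pm T_1/2$. Thus $z=0$, all the jumps vanish, and $\ell_j=0$. This proves
\eqref{onto}. \hfill$\Box$

\subsection{The case (M3)}

Take $R_0=2R$ and $R_2=3R$. We show that, for large $|t|$,
\begin{equation}\label{decay}
\|K(t)\|^2\le C\,|t|^{-(1-\theta)/2}.
\end{equation}
Here and below the constants depend only on $R$, $\kappa$ and $\theta$. Given \eqref{decay}, we fix
$T_0$ so large that $\|\mathcal K\|<1$ for $T_1=T_0$. Then \eqref{onto} follows from \eqref{param}.
By time reversal we may assume that $t>0$.

{\it Smooth coefficients.}
Suppose first that $\rho$ and $\gamma$ are smooth, satisfy the inequalities in (M3), and equal $1$
and $I_3$ outside $B_{2R}$. Let $v$ be a solution with smooth Cauchy data supported in $B_{3R}$. Let
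$$
e=\int_{\R^3}\big(\rho\,v_t^2+\gamma\nabla v\cdot\nabla v\big)dx
$$
be its conserved energy. For $S\ge3R$, let $e_S(t)$ be the same integral over $B_S$. Put
$$
M(t)=te+2\int_{\R^3}\rho\,v_t\,(x\cdot\nabla v+v)\,dx .
$$
Integration by parts gives
\begin{equation}\label{mor}
M'(t)=\int_{\R^3}\big((x\cdot\nabla\gamma)\nabla v\cdot\nabla v-(x\cdot\nabla\rho)v_t^2\big)dx
\le\theta\,e_S(t).
\end{equation}

By Hardy's inequality $\|v/|x|\|_{L^2}\le2\|\nabla v\|_{L^2}$, the part of the integral in $M(t)$
over $B_S$ is at most $CSe$ in modulus. In particular $|M(0)|\le CSe$. For the remaining part,
note that $r=|x|\le t+3R$ on the support of $v$, and that
$$
\int_{r>S}\Big(v_r+\frac vr\Big)^2dx=\int_{r>S}v_r^2\,dx-\frac1S\int_{r=S}v^2\,dS
\le\int_{r>S}|\nabla v|^2dx .
$$
Therefore
$$
\Big|2\int_{r>S}v_t\,(x\cdot\nabla v+v)\,dx\Big|\le(t+3R)\big(e-e_S(t)\big).
$$
Integrating \eqref{mor} and inserting these bounds, we obtain
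$$
t\,e_S(t)\le CSe+\theta\int_0^te_S(s)\,ds .
$$
Call the right-hand side $H(t)$. Then $tH'\le\theta H$ and $H(S)\le CSe$. Hence
$H(t)\le CSe\,(t/S)^\theta$, and so
$$
e_S(t)\le Ce\,(S/t)^{1-\theta},\qquad t\ge S.
$$

Let $\bar v$ be the mean of $v(t)$ over $B_S$. The Sobolev inequalities give
$$
\|v(t)-\bar v\|^2_{L^6(B_S)}\le Ce_S(t),\qquad
|\bar v|^2\le CS^{-1}\|v(t)\|^2_{L^6(\R^3)}\le CS^{-1}e,
$$
with $C$ independent of $S$. Thus
$$
\|(v,v_t)(t)\|^2_{\mathcal H_0}\le Ce\,\big((S/t)^{1-\theta}+S^{-1}\big).
$$
The choice $S=\sqrt t$ gives \eqref{decay}, since smooth data are dense.

{\it Measurable coefficients.}
Let $m_\epsilon\ge0$ be a smooth approximate identity at $I_3$ on the space of $3\times3$ matrices.
Put
$$
\tilde\gamma_\epsilon(x)=\int\gamma(\Theta x)\,m_\epsilon(\Theta)\,d\Theta,
$$
and define $\tilde\rho_\epsilon$ in the same way. These are smooth for $x\ne0$. They satisfy the
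inequalities in (M3), because $x\cdot\nabla$ commutes with linear changes of variables.

Let $0\le\chi_\epsilon\le1$ be smooth, radial and nonincreasing, equal to $1$ near the origin and
supported in $B_\epsilon$. Set
$$
\gamma_\epsilon=\chi_\epsilon\kappa I_3+(1-\chi_\epsilon)\tilde\gamma_\epsilon,\qquad
\rho_\epsilon=\chi_\epsilon\kappa^{-1}+(1-\chi_\epsilon)\tilde\rho_\epsilon .
$$
These coefficients are smooth, have the same bounds, and still satisfy the inequalities in (M3).
For small $\epsilon$ they are trivial outside $B_{2R}$. Along a sequence $\epsilon\to0$ they
converge to $\gamma$ and $\rho$ a.e.

Fix Cauchy data $\mathsf e\,y$. The corresponding solutions $v_\epsilon$ are bounded in
$\mathcal H$ on bounded time intervals, and $\rho_\epsilon\partial_tv_\epsilon$ is equicontinuous in
$H^{-1}(\R^3)$. Any weak limit solves the equation with coefficients $(\rho,\gamma)$. By uniqueness,
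$(v_\epsilon,\partial_tv_\epsilon)(t)$ converges weakly in $\mathcal H$ to $U(t)\mathsf e\,y$ for each
$t$. Now \eqref{decay} follows from the weak lower semicontinuity of the norm. \hfill$\Box$

\section{Conclusion and further problems}

Under (M1), (M2) or (M3), one generic wave observed over a finite time interval determines the
Dirichlet-to-Neumann map at all frequencies. The map is obtained by minimizing a quadratic
function of the data, and the minimum value controls the error. The following questions are not
settled here.

\medskip
\noindent$\bullet$ The set of complete $f$ depends on the medium. Countably many media have a
common complete $f$, by Baire's theorem. We do not know whether one smooth $f$ determines all
media in finite time. Our result does not apply to a prescribed source such as a point source.

\noindent$\bullet$ The sources considered here surround the medium, whereas in \cite{I} they are
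supported in a ball. Lemma \ref{L1} is where this is needed.

\noindent$\bullet$ General trapping media are not covered. This includes slow inclusions with a
jump, which trap rays by total reflection. Theorem \ref{T1} holds for them, but we cannot show
that complete $f$ exist.

\noindent$\bullet$ The proof gives no rate of convergence in \eqref{formula}, and no bound on the
size of the weights $g_j$.

\end{document}
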